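\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{The Coherence Threshold for Group Frames over Fields of Fixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A multiplicative subgroup of size $m$ in the field with $n=p^r$ elements selects $m$ rows of a group Fourier matrix, which is a Hadamard matrix when $p=2$. The columns form a tight frame whose coherence is a normalized Gauss period. Classical estimates control this coherence when $m$ is larger than $\sqrt n$, and sum-product methods reach $m=n^{C/\log\log n}$.

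In this work, we find the size at which low coherence sets in when $p$ is fixed. If the subgroup has index at least $n^\delta$ over its intersection with every proper subfield, we show that the coherence is at most $4n^{-c(\delta/\log^3 r)^{2+\eps}}$. It therefore tends to zero once this index exceeds $\exp((\log n)^{1/2+\eps})$. Subgroups of rank-one tensors show that the exponents $2$ and $1/2$ are both optimal. The bound also holds for geometric progressions, so every window of length $2^{r^{1/2+\eps}}$ in a binary maximal-length sequence of period $2^r-1$ is asymptotically balanced. The proof rests on a new bound for the intersection of a subspace with a set having few products.
\end{abstract}

\section{Introduction:\\ Coherence and Exponential Sums}
\label{sec:intro}

Let $f_1,\dots,f_n$ be unit vectors in $\C^m$, arranged as the columns of a matrix $\M$. They form a \textit{tight frame} if $\M\M^*=\frac nm\mathbf I$, and their \textit{coherence} is
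\begin{align*}
\mu:=\max_{i\ne j}|\langle f_i,f_j\rangle|.
\end{align*}
Applications in coding and sparse recovery call for structured frames in which $\mu$ is small and $n$ is much larger than $m$.

Thill and Hassibi \cite{TH} obtain such frames by letting a group of automorphisms select rows of a group Fourier matrix. Their principal example comes from the field $\F_n$, where $n=p^r$. Put $\omega=e^{2\pi i/p}$, let $\Tr$ be the trace to $\F_p$, and for a set $A\subseteq\F_n^\times$ of size $m$ define
\begin{align}
\M=\frac1{\sqrt m}\left[\omega^{\Tr(ax)}\right]_{a\in A,\ x\in\F_n}. \label{eqn:M}
\end{align}
The rows are distinct characters, so the frame is tight. Its coherence is
\begin{align*}
\mu=\max_{z\ne0}|c_z|,\qquad c_z:=\frac1m\sum_{a\in A}\omega^{\Tr(az)}.
\end{align*}
When $A$ is a subgroup, the sums $mc_z$ are the Gauss periods, which also determine the weights of irreducible cyclic codes. The bounds in \cite{TH} are of order $\sqrt n/m$, and give no information when $m$ is much smaller than $\sqrt n$. We ask how small the subgroup can be before the construction stops working.

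Bourgain, Glibichuk and Konyagin \cite{BGK} proved that subgroups of size $n^\delta$ in prime fields satisfy $\mu\le n^{-c(\delta)}$. Bourgain and Chang \cite{BC} extended this to all finite fields, for subgroups that are not concentrated in a subfield. In the explicit versions of these theorems \cite{Bourgain,BG}, the saving $c(\delta)$ is exponentially small in $1/\delta$, which limits them to $m\ge n^{C/\log\log n}$. We know of no earlier bound that covers substantially smaller subgroups, even for $p=2$.

More recently, the proof of Marton's conjecture by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2} has given a new way to treat bilinear sums in fixed characteristic. Following Ben-Sasson and Ron-Zewi \cite{BR}, one shows that a large sum forces concentration on a subspace, and then rules out such concentration. Lewko \cite{Lewko} carries this out for the moment curve, and Li \cite{Li} also uses Marton's conjecture to construct two-source extractors at every fixed entropy rate. We follow the same two-step outline. To find the correct threshold, we need a version of each step that loses only an arbitrarily small power of $1/\delta$, apart from factors of $\log r$.

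In Section \ref{sec:frames} we state our coherence bound, show that its exponent is optimal, and apply it to Hadamard matrices. In Section \ref{sec:reduction} we deduce the bound from two theorems about subspaces, which are proved in Appendices \ref{app:subspace} and \ref{app:spectrum}.

Throughout, $p$ is a fixed prime and $r\ge2$. Subspaces and dimensions are over $\F_p$. From here on, logarithms and entropies are to base $p$ unless another base is shown. All constants may depend on $p$.

\section{Frames from Small Subgroups of Finite Fields}
\label{sec:frames}

\subsection{Bounding the Coherence}

If $A$ lies in a dilate of a proper subfield, then some nontrivial character is constant on $A$ and $\mu=1$. The following condition, which for subgroups is essentially that of \cite{BC}, measures the distance from this situation.

\begin{definition}
Let $0<\delta\le1$. A nonempty set $A\subseteq\F_n^\times$ is \textit{$\delta$-spread} if $|A\cap yF|\le n^{-\delta}|A|$ for every proper subfield $F$ and every $y\in\F_n^\times$. We write
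\begin{align*}
\delta_*:=\delta/(\log_2r)^3 .
\end{align*}
\end{definition}

A $\delta$-spread set has at least $n^\delta$ elements. Our main result applies to geometric progressions, and so in particular to all subgroups of the cyclic group $\F_n^\times$.

\begin{theorem}
\label{thm:main}
For every prime $p$ and every $\eps>0$ there is a constant $c>0$ with the following property. If $A=\{1,g,\dots,g^{m-1}\}\subseteq\F_n^\times$ has $m$ elements and is $\delta$-spread, then the frame (\ref{eqn:M}) has coherence
\begin{align*}
\mu\le4\,n^{-c\,\delta_*^{2+\eps}}.
\end{align*}
\end{theorem}

\begin{IEEEproof}
See Section \ref{sec:reduction}.
\end{IEEEproof}

In particular, $\mu\to0$ whenever $n^\delta\ge p^{r^{1/2+\eps}}$ for a fixed $\eps>0$. The theorem is meant for $\delta$ tending to zero. When $\delta$ is fixed, the logarithms in $\delta_*$ make it weaker than the bound in \cite{BC}.

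\subsection{Frames from Rank-One Tensors}

The next example shows that Theorem \ref{thm:main} has the right dependence on $\delta$.

\begin{theorem}
\label{thm:sharp}
Let $Q$ be a power of $p$, let $a\ge3$, and put $n=Q^{a(a+1)}$ and $\delta=\frac1{2(a+1)}$. The subgroup $A=\F_{Q^a}^\times\cdot\F_{Q^{a+1}}^\times$ of $\F_n^\times$ is $\delta$-spread, and its frame has coherence
\begin{align*}
\mu\ge\frac1{2Q}\ge\frac12\,n^{-6\delta^2}.
\end{align*}
\end{theorem}

\begin{IEEEproof}
The two fields generate $\F_n$, so a proper subfield $F$ fails to contain one of them, say $E$. Then $|E\cap F|\le\sqrt{|E|}$, and
\begin{align*}
[A:A\cap F]\ge[E^\times:E^\times\cap F]\ge\sqrt{|E|}\ge Q^{a/2}=n^\delta.
\end{align*}
Each set $A\cap yF$ is empty or a coset of $A\cap F$, so $A$ is $\delta$-spread.

Let $T_1$ and $T_2$ be the traces from the two fields to $\F_Q$. Since $\F_n$ is their tensor product over $\F_Q$, the trace of $xy$ to $\F_Q$ is $T_1(x)T_2(y)$. Choose $x\in\F_{Q^a}^\times$ and $y\in\F_{Q^{a+1}}^\times$ uniformly and independently, so that $xy$ is uniform on $A$. The event $T_1(x)=0$ has probability $\pi=\frac{Q^{a-1}-1}{Q^a-1}\ge\frac3{4Q}$. Averaging over $y$ first gives
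\begin{align*}
c_1=\pi-\frac{1-\pi}{Q^{a+1}-1}\ge\frac1{2Q}.
\end{align*}
Finally, $\frac1{a(a+1)}\le6\delta^2$.
\end{IEEEproof}

Taking $Q=p$ gives subgroups with $n^\delta=p^{(1/2+o(1))\sqrt r}$ and $\mu\ge\frac1{2p}$. Together, the two theorems place the threshold for $\mu\to0$ at $n^\delta=p^{r^{1/2+o(1)}}$.

\subsection{Hadamard Frames and Maximal-Length Sequences}

There are two natural cases in which no hypothesis on subfields is needed.

\begin{corollary}
\label{cor:hadamard}
Let $\eps>0$, and let $r$ be sufficiently large in terms of $p$ and $\eps$. Suppose that either
\begin{itemize}
\item $r$ is prime and $A$ is a subgroup of $\F_n^\times$ of size $m$, or
\item $g$ generates $\F_n^\times$ and $A=\{1,g,\dots,g^{m-1}\}$, for any $m<n$.
\end{itemize}
Then the frame (\ref{eqn:M}) has coherence $\mu\le4\,p^{-(\log m)^2/r^{1+\eps}}$.
\end{corollary}

\begin{IEEEproof}
The bound is trivial if $m<p^2$. In the first case $|A\cap yF|<p$. In the second, $g$ has order greater than $\sqrt n$ modulo $F^\times$, so $|A\cap yF|\le\lceil m/\sqrt n\rceil$. In both cases $A$ is $\delta$-spread with $\delta=\frac{\log m}{3r}\ge\frac1{2r}$. Apply Theorem \ref{thm:main} with $\eps/2$ in place of $\eps$.
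\end{IEEEproof}

For $p=2$, the second case selects any desired number of rows from the $2^r\times2^r$ Sylvester--Hadamard matrix. The sequences $(\Tr(zg^i))_{i\ge0}$ with $z\ne0$ are the shifts of a maximal-length shift register sequence. Thus in every window of length $m\ge2^{r^{1/2+\eps}}$ of such a sequence, the proportion of ones tends to $\frac12$.

These frames also have the Strong Coherence Property of \cite{BCJ,MBC}, which asks that $\mu\le\frac1{164\ln n}$ and that the average coherence be at most $\mu/\sqrt m$. The second requirement is verified in \cite{TH} for $m\le n/2$. The first follows from Corollary \ref{cor:hadamard} for $m\ge p^{r^{1/2+\eps}}$ and large $r$. The number of frame vectors can therefore be as large as $p^{(\log m)^{2-\eps}}$.

\section{Reducing Large Inner Products to Subspaces}
\label{sec:reduction}

Our first tool says that a spread set with few products has only a small fraction of its elements in any subspace of large codimension.

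\begin{theorem}
\label{thm:subspace}
For every $\eps>0$ there is $c>0$ such that the following holds. If $A\subseteq\F_n^\times$ is $\delta$-spread and $|AA|\le K|A|$, then every subspace $V\subseteq\F_n$ with $\dim V\le0.85r$ satisfies
\begin{align*}
|A\cap V|\le pK\,n^{-c\,\delta_*^{1+\eps}}|A|.
\end{align*}
\end{theorem}

\begin{IEEEproof}
See Appendix \ref{app:subspace}.
\end{IEEEproof}

Our second tool produces such a subspace from many large Fourier coefficients. It makes no use of multiplicative structure.

\begin{theorem}
\label{thm:spectrum}
For every $\eps>0$ there is $C$ such that the following holds. Let $X$ be a random element of $\F_n$, put $\varphi(z)=|\E\,\omega^{\Tr(zX)}|^2$, and let $1\le k\le r$ be real. If $\varphi(z)\ge p^{-k}$ for at least $n^{1/4}$ values of $z$, then there are a subspace $V$ with $\dim V\le4r/5$ and an element $y$ such that
\begin{align*}
\Prob(X\in y+V)\ge p^{-Ck(r/k)^\eps}.
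\end{align*}
\end{theorem}

\begin{IEEEproof}
See Appendix \ref{app:spectrum}.
\end{IEEEproof}

Combining these gives a bilinear estimate.

\begin{theorem}
\label{thm:bilinear}
For every $\eps>0$ there is $c>0$ such that the following holds. If $A,B\subseteq\F_n^\times$ are $\delta$-spread, $|AA|\le2|A|$ and $|BB|\le2|B|$, then for every $z\ne0$,
\begin{align*}
\left|\frac1{|A||B|}\sum_{a\in A}\sum_{b\in B}\omega^{\Tr(zab)}\right|\le2\,n^{-c\,\delta_*^{2+\eps}}.
\end{align*}
\end{theorem}

\begin{IEEEproof}
Call the normalized sum $S$. Put $k=c_1\delta_*^{1+\eps/2}r$, where $c_1\le\frac1{20}$ is a small constant. It suffices to show that $|S|\le2n^{-k^2/(36r^2)}$. If $k<1$, the right side is at least $2p^{-c_1}\ge1$. We may therefore assume $k\ge1$, and hence $r\ge20$.

Let $X$ be uniform on $A$, and suppose that $\varphi\ge p^{-k}$ at $n^{1/4}$ or more points. Choose $\eps'\in(0,1)$ with $\frac{1+\eps'}{1-\eps'}\le1+\frac\eps2$. The coset supplied by Theorem \ref{thm:spectrum} spans a subspace of dimension at most $4r/5+1\le0.85r$. Theorem \ref{thm:subspace} then gives
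\begin{align*}
(C+2)\,k(r/k)^{\eps'}\ge c\,\delta_*^{1+\eps'}r,
\end{align*}
which is false if $c_1$ is small enough. So there are fewer than $n^{1/4}$ such points.

Choose an even integer $t$ with $r/k\le t\le3r/k$. Let $\rho_A$ be the distribution of $X_1-X_2+\dots-X_t$, where the $X_i$ are independent copies of $X$. By Parseval's identity,
\begin{align*}
\|\rho_A\|_2^2=\frac1n\sum_{w\in\F_n}\varphi(w)^t\le\frac{n^{1/4}+np^{-kt}}n\le2n^{-3/4}.
\end{align*}
The same holds for $\rho_B$. We now apply H\"older's inequality in each variable, as in \cite{BGK}, and then use Cauchy--Schwarz and Parseval:
\begin{align*}
|S|^{t^2}\le\Big(\sum_y\rho_B(y)\,\E\,\omega^{\Tr(zXy)}\Big)^t
\le\sum_{x,y}\rho_A(x)\rho_B(y)\,\omega^{\Tr(zxy)}
\le\sqrt n\,\|\rho_A\|_2\|\rho_B\|_2 .
\end{align*}
The right side is at most $2n^{-1/4}$, so $|S|\le2n^{-1/(4t^2)}\le 2n^{-k^2/(36r^2)}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
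We may assume $\mu\ge4n^{-\delta/2}$. Choose $z\ne0$ with $|c_z|=\mu$, and let $B=\{g^j:0\le j<\lceil\mu m/4\rceil\}$. This is a subset of $A$ with $|B|\ge n^{-\delta/2}|A|$, so both sets are $\frac\delta2$-spread. As geometric progressions, they satisfy $|AA|\le2|A|$ and $|BB|\le2|B|$. For $g^j\in B$ we have $|c_{zg^j}-c_z|\le2j/m\le\mu/2$. The average of $c_{zb}$ over $b\in B$ thus has magnitude at least $\mu/2$, and Theorem \ref{thm:bilinear} completes the proof.
\end{IEEEproof}

\section{Conclusion}

Over a fixed alphabet, the finite field frames of \cite{TH} have coherence tending to zero for subgroups as small as $\exp((\log n)^{1/2+\eps})$, provided that they are correspondingly spread with respect to subfields. Rank-one tensors show that this hypothesis cannot guarantee more.

Several questions remain. We expect that the factors of $\log r$ can be removed from Theorem \ref{thm:main}. When $r$ is prime the tensor obstruction is absent, and Corollary \ref{cor:hadamard} may hold for much smaller $m$. Finally, our constants depend on $p$, so the argument gives nothing for prime fields.

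\appendices

\section{Intersections with Subspaces: Proof of Theorem \ref{thm:subspace}}
\label{app:subspace}

Suppose that $V$ contains a large part $T$ of $A$. We will consider the dilates $x^{-1}V$ for $x\in T$. Either a few of them intersect in a much smaller subspace, and we repeat the argument there, or they determine a subspace that is almost invariant under many multiplications. The second outcome will turn out to be impossible unless $T$ is small.

We measure almost-invariance with the metric
\begin{align*}
\dist(W,W')=\dim W+\dim W'-2\dim(W\cap W'),
\end{align*}
which is preserved by dilation. For a random $d$-dimensional subspace $\mathbf V$ of $\F_n$ and a number $\lambda>0$, put
\begin{align*}
f(W)=\E\dim(W\cap\mathbf V),\qquad f_\lambda(W)=f(W)-\lambda\dim W,\qquad\psi_f(\lambda)=\max_Wf_\lambda(W).
\end{align*}
If $\mathbf V$ is a uniformly chosen entry of a list, we call $f$ the function of that list. We always have
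\begin{align}
f(W)+f(W')\le f(W+W')+f(W\cap W'). \label{eqn:super}
\end{align}
Hence the maximizers of $f_\lambda$ are closed under sums, and there is a largest one, $W_f(\lambda)$. This is the usual construction of a Harder--Narasimhan filtration. Since $f_\lambda(0)=0$ and $f(W)\le\min(d,\dim W)$,
\begin{align}
0\le\psi_f(\lambda)\le\dim W_f(\lambda)\le d/\lambda. \label{eqn:dimW}
\end{align}

\begin{lemma}
\label{lem:compare}
\begin{enumerate}
\item[(a)] If $\lambda<\lambda'$, then for all subspaces $W$ and $W'$,
\begin{align*}
(\lambda'-\lambda)\big(\dim W-\dim(W\cap W')\big)\le\big[\psi_f(\lambda')-f_{\lambda'}(W)\big]+\big[\psi_f(\lambda)-f_\lambda(W')\big].
\end{align*}
In particular, $W_f(\lambda')\subseteq W_f(\lambda)$.
\item[(b)] If $f$ and $g$ are the functions of two lists of length $N$ that differ, up to order, in at most one entry, then $W_g(\lambda+\frac1N)\subseteq W_f(\lambda)$.
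\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Write $e=\dim W-\dim(W\cap W')=\dim(W+W')-\dim W'$. By (\ref{eqn:super}),
\begin{align*}
f_{\lambda'}(W\cap W')+f_\lambda(W+W')\ge f_{\lambda'}(W)+f_\lambda(W')+(\lambda'-\lambda)e,
\end{align*}
which gives (a). For (b), take $W=W_g(\lambda+\frac1N)$ and $W'=W_f(\lambda)$. Passing from $W\cap W'$ to $W$ increases each intersection dimension by an amount between $0$ and $e$. Therefore
\begin{align*}
f(W+W')-f(W')\ge f(W)-f(W\cap W')\ge g(W)-g(W\cap W')-\frac eN\ge\lambda e,
\end{align*}
where the last step uses the maximality of $W$. So $W+W'$ maximizes $f_\lambda$, and $W\subseteq W'$.
\end{IEEEproof}

The next lemma is a version, for finitely many powers of one element, of the principle that an almost invariant subspace is close to an invariant one (compare \cite{KP}).

\begin{lemma}
\label{lem:powers}
Suppose that $u\in\F_n$ lies in no proper subfield, and let $W$ have dimension $w$. Then $\dist(W,u^jW)\ge\frac23\min(w,r-w)$ for some $1\le j\le3r+3$.
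\end{lemma}

\begin{IEEEproof}
Let $N=3r+3$, and let $f$ be the function of the list $(u^jW)_{j=1}^N$. Multiplying this list by $u$ changes only one entry, so Lemma \ref{lem:compare}(b) gives $uW_f(\lambda+\frac1N)\subseteq W_f(\lambda)$. Among the $r+2$ nested subspaces $W_f(i/N)$ with $r+1\le i\le2r+2$, two consecutive ones coincide. Thus $W_f(\lambda)$ is invariant under $u$ for some $\lambda\in[\frac13,\frac23]$. Since $\F_p[u]=\F_n$, it equals $0$ or $\F_n$.

In the first case $f_\lambda(W)\le0$, so $w-f(W)\ge w/3$. In the second, $f(W)-\lambda w\le w-\lambda r$, so $w-f(W)\ge(r-w)/3$. The average of $\dist(W,u^jW)$ is $2(w-f(W))$, and the lemma follows.
\end{IEEEproof}

Put $J=\lceil\log_2(3r+4)\rceil$. To control all the powers in Lemma \ref{lem:powers}, it is enough to control the $J$ powers $u^{2^i}$. We arrange this by a pigeonhole argument in the spirit of \cite{CRS}.

\begin{lemma}
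\label{lem:invariant}
Let $A$ be $\delta$-spread, let $L\ge p$, and let $\Gamma$ be a subset of a dilate of $A$ with $|\Gamma|\ge|A|/L$ and $|\Gamma\Gamma|\le L|\Gamma|$. Suppose that a subspace $W$ of dimension $w$ satisfies
\begin{align*}
\dist(xW,yW)<\frac{\min(w,r-w)}{3J}\qquad\text{for all }x,y\in\Gamma.
\end{align*}
Then $\delta r\le10J\log L$.
\end{lemma}

\begin{IEEEproof}
Let $\Lambda=\Gamma\Gamma^{-1}$, and write $\Lambda^j$ for its $j$-fold product set. The Pl\"unnecke--Ruzsa inequality gives $|\Lambda^4\Gamma|\le L^9|\Gamma|$. By Ruzsa's covering lemma, $\Lambda^4$ is covered by at most $L^9$ dilates of $\Lambda$. (See \cite{TV} for both facts.)

We construct sets $\Gamma=\Gamma_0\supseteq\Gamma_1\supseteq\dots\supseteq\Gamma_{J-1}$ such that $|\Gamma_{i+1}|\ge L^{-9}|\Gamma_i|$ and $(x/y)^{2^i}\in\Lambda^2$ for all $x,y\in\Gamma_i$. Given $\Gamma_i$, fix $y\in\Gamma_i$. Then $(x/y)^{2^{i+1}}\in\Lambda^4$ for every $x\in\Gamma_i$. We let $\Gamma_{i+1}$ consist of those $x$ for which this element falls in the most popular of the covering dilates.

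Now let $u=x/y$ with $x,y\in\Gamma_{J-1}$. Writing $j\le3r+3$ in binary shows that $u^j\in\Lambda^{2J}$. The triangle inequality then gives $\dist(W,u^jW)<\frac23\min(w,r-w)$. By Lemma \ref{lem:powers}, $u$ lies in a proper subfield. There are at most $r$ subfields, so fixing $y$ gives
\begin{align*}
L^{-9J}|A|\le|\Gamma_{J-1}|\le r\,n^{-\delta}|A|.
\end{align*}
Take logarithms and use $\log r\le J\le J\log L$.
\end{IEEEproof}

To produce the almost invariant subspace we use random sampling, as Croot and Sisask \cite{CS} do to produce almost-periods. The sampling error is controlled by replacing one sample, an argument familiar from learning theory \cite{BE}.

\begin{IEEEproof}[Proof of Theorem \ref{thm:subspace}]
For a nonempty subset $T$ of a dilate of $A$, define its \textit{cost} to be $s=\log(pK|A|/|T|)\ge1$. We must show that $A\cap V$, if nonempty, has cost at least $c\,\delta_*^{1+\eps}r$.

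We begin with a counting observation. Let $\F_n^\times$ act diagonally on $j$-tuples of nonzero elements. An orbit meeting the Cartesian power $T^{\times j}$ has at least $|A|$ points in $(TA)^{\times j}$, and $|TA|\le K|A|\le p^s|T|$. Hence there are at most $p^{js}|T|^j/|A|$ such orbits. It follows that:
\begin{itemize}
\item[($*$)] If $\mathcal G$ contains at least half of $T^{\times j}$, then for some $\x\in\mathcal G$ the set $\Gamma=\{u:u\x\in\mathcal G\}$ has at least $\frac12p^{-js}|A|$ elements. This set lies in $x_1^{-1}T$ and has cost at most $(j+2)s$.
\end{itemize}

Choose $\theta\in(0,\frac1{100}]$ so small that $j:=1+\lceil20\ln(1/\theta)\rceil$ satisfies $j+2\le(42\theta)^{-\eps}$. Consider any set $T$ of cost $s$ inside a subspace $V$ of dimension $d\le0.85r$. Let $f$ be the function of the list $(x^{-1}V)_{x\in T}$. There are two cases.

\textit{Case 1: $\psi_f(0.95)\le\theta d$.} Let $x_1,\dots,x_j$ be independent and uniform in $T$, and put $D_i=x_1^{-1}V\cap\dots\cap x_i^{-1}V$. Then
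\begin{align*}
\E\dim D_{i+1}=\E f(D_i)\le0.95\,\E\dim D_i+\theta d.
\end{align*}
Thus $\E\dim D_j\le21\theta d$, and at least half of the tuples have $\dim D_j\le42\theta d$. Apply ($*$) to these tuples. The resulting $\Gamma$ lies in the subspace $D_j$ belonging to $\x$. We have found a set of cost at most $(j+2)s$ inside a subspace of dimension at most $42\theta d$.

\textit{Case 2: $\psi_f(0.95)>\theta d$.} We claim that
\begin{align}
\delta r\le C_\theta\,s\,(\log_2r)^3. \label{eqn:terminal}
\end{align}
Put $k=\lceil4000J/\theta\rceil$ and $N=k^2$. For a uniform $\x\in T^{\times N}$, let $f^\x$ be the function of the list $(x_i^{-1}V)_{i=1}^N$, and abbreviate $W_{f^\x}(\lambda)$ to $W_\x(\lambda)$. The functions $w(\lambda)=\E\dim W_\x(\lambda)$ and $w^*(\lambda)=\dim W_f(\lambda)$ are nonincreasing, with values in $[0,2d]$ for $\lambda\ge\frac12$. Averaging over $[0.90,0.94]$, we find $\lambda$ in this interval with
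\begin{align}
k\Big[w\big(\lambda-\tfrac1N\big)-w(\lambda)\Big]+\Big[w^*\big(\lambda-\tfrac1k\big)-w^*\big(\lambda+\tfrac1k\big)\Big]\le\frac{150d}k. \label{eqn:goodlambda}
\end{align}
Set $Y_\x=W_\x(\lambda-\frac1N)$ and $e(\x)=\psi_f(\lambda)-f_\lambda(Y_\x)\ge0$.

Let $\x'$ be obtained from $\x$ by replacing its first entry with an independent sample $x'$. Lemma \ref{lem:compare}(b) gives $W_{\x'}(\lambda)\subseteq Y_\x$. By symmetry among the entries of $\x'$,
\begin{align*}
\E f(Y_\x)&=\E\dim(Y_\x\cap x'^{-1}V)\ge\E\dim(W_{\x'}(\lambda)\cap x'^{-1}V)\\
&=\E f^{\x'}(W_{\x'}(\lambda))=\E\,\psi_{f^{\x'}}(\lambda)+\lambda w(\lambda)\ge\psi_f(\lambda)+\lambda w(\lambda).
\end{align*}
The last step holds because $\E f^{\x'}=f$. Consequently $\E\,e(\x)\le w(\lambda-\frac1N)-w(\lambda)$.

Now put $W=W_f(\lambda-\frac1k)$ and $W^-=W_f(\lambda+\frac1k)\subseteq W$. By Lemma \ref{lem:compare}(a), the codimensions of $Y_\x\cap W$ in $Y_\x$ and of $Y_\x\cap W^-$ in $W^-$ are both at most $ke(\x)$. Hence
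\begin{align*}
\dist(Y_\x,W)\le2ke(\x)+\dim W-\dim W^-.
\end{align*}
By (\ref{eqn:goodlambda}), the mean of the right side is at most $300d/k$. So at least half of the tuples satisfy $\dist(Y_\x,W)\le600d/k$. Apply ($*$) to them. Since $Y_{u\x}=u^{-1}Y_\x$, we obtain a set $\Gamma$ of cost at most $(N+2)s$ with
\begin{align*}
\dist(uW,u'W)\le\frac{1200d}k<\frac{\theta d}{3J}\qquad\text{for all }u,u'\in\Gamma.
\end{align*}
By (\ref{eqn:dimW}), we have $\dim W\ge\psi_f(0.95)>\theta d$ and $\dim W\le d/0.89\le0.96r$. In particular, $r-\dim W\ge\theta d$. Lemma \ref{lem:invariant} with $L=p^{(N+2)s}$ gives $\delta r\le10J(N+2)s$, which proves (\ref{eqn:terminal}).

Inequality (\ref{eqn:terminal}) also holds if $d<\delta r/2$, because then $|T|\le p^d$ and $|A|\ge p^{\delta r}$ force $s\ge\delta r/2$. Starting with $T=A\cap V$, we apply Case 1 repeatedly until either Case 2 occurs or the dimension falls below $\delta r/2$. This takes at most $1+\ln(2/\delta)/\ln\frac1{42\theta}$ steps. By the choice of $\theta$, the cost grows by a factor of at most $(j+2)(2/\delta)^\eps$. So (\ref{eqn:terminal}) shows that the initial cost is at least $c\,\delta^{1+\eps}r/(\log_2r)^3\ge c\,\delta_*^{1+\eps}r$.
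\end{IEEEproof}

\section{Many Large Fourier Coefficients: Proof of Theorem \ref{thm:spectrum}}
\label{app:spectrum}

Write $\HH$ for Shannon entropy, and $\xi_W$ for a uniform element of a subspace $W$, independent of everything else. The Ruzsa distance is $d[X;Y]=\HH(X-Y)-\frac12\HH(X)-\frac12\HH(Y)$, computed with independent copies. It is unchanged by translating either variable, satisfies the triangle inequality, and obeys
\begin{align}
|\HH(Y)-\dim W|\le2d[Y;\xi_W],\qquad\HH(Y\bmod W)\le2d[Y;\xi_W]; \label{eqn:ruzsa}
\end{align}
see \cite{GMT}. We use Marton's conjecture in both of its forms.

\begin{theorem}[\cite{GGMT1,GGMT2}]
\label{thm:marton}
There is a constant $C_p$ such that the following hold in every finite-dimensional vector space over $\F_p$.
\begin{enumerate}
\item[(a)] If $B$ is nonempty and $|B+B|\le K|B|$, then $B$ is covered by at most $(2K)^{C_p}$ cosets of a subspace of size at most $|B|$.
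\item[(b)] For any random elements $X$ and $Y$, there is a subspace $W$ with $d[X;\xi_W]\le C_p\,d[X;Y]$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
These are Theorems 1.1 and 1.3 of \cite{GGMT2}.
\end{IEEEproof}

Theorem \ref{thm:marton} is informative when adding two independent copies increases the entropy by a factor close to $1$. We need to reach this situation from any factor bounded away from $2$. Cohen \cite{Cohen} does this for sets of moderate doubling in characteristic two. We require a dual statement about dense sets, so we work with an abstract rank function. Identity (\ref{eqn:fibring}) below, and its use to obtain conditional independence, are modeled on the fibring argument of \cite{GGMT1,GGMT2}.

\begin{definition}
Consider the finitely supported sequences over $\F_p$, with basis $e_1,e_2,\dots$. A \textit{rank function} is a real function $h$ on their finite-dimensional subspaces such that $h(0)=0$ and:
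\begin{itemize}
\item $h$ is nondecreasing and is invariant under permutations of the coordinates;
\item $h(U+U')+h(U\cap U')\le h(U)+h(U')$, with equality when $U$ and $U'$ have disjoint supports.
\end{itemize}
For a tuple of vectors $\va$ with span $\sn\va$, put $h(\va\mid U)=h(\sn\va+U)-h(U)$. A \textit{pair} $(\va,U;\va',U')$ consists of two tuples of the same length and two subspaces, such that $\sn\va+U$ and $\sn{\va'}+U'$ have disjoint supports. We associate to it the numbers
\begin{align*}
\sigma=\tfrac12\big(h(\va\mid U)+h(\va'\mid U')\big),\qquad\Sigma=h(\va+\va'\mid U+U').
\end{align*}
\end{definition}

As with entropy, the chain rule holds, and enlarging $U$ cannot increase $h(\va\mid U)$. Conditioning additionally on $\va$ or on $\va'$ shows that
\begin{align}
\Sigma\ge\max\big(h(\va\mid U),\,h(\va'\mid U')\big). \label{eqn:summax}
\end{align}
By a \textit{copy} of a configuration of vectors we mean its image under a permutation of the coordinates.

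\begin{lemma}
\label{lem:rank}
For $\theta,\gamma\in(0,1)$ there are $N$ and $c>0$ with the following property. Every rank function with $h(e_1)\le1$ and $h(e_1+e_2)\le2h(e_1)-\theta$ has a pair of length one, supported on the first $N$ coordinates, with $\Sigma\le(1+\gamma)\sigma-c$.
\end{lemma}

\begin{IEEEproof}
If $h(e_1)\le1$, then $h(U)$ is at most the size of the support of $U$. The rank functions in the statement therefore form a compact set under pointwise convergence. So it suffices to show that each has a pair of length one with $\Sigma<(1+\gamma)\sigma$. Suppose that $h$ has none. Let $\beta$ be the infimum of $\Sigma/\sigma$ over pairs of length one with $\sigma>0$. Then $1<\beta<2$.

Define the \textit{excess} of a pair to be $\ex=\Sigma-\beta\sigma$. The chain rule gives
\begin{align}
\ex\big((\va,\vb),U;(\va',\vb'),U'\big)=\ex(\va,U;\va',U')+\ex\big(\vb,U+\sn\va;\vb',U'+\sn{\va'}\big)+I, \label{eqn:fibring}
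\end{align}
where
\begin{align*}
I=h(\vb+\vb'\mid U+U'+\sn{\va+\va'})-h(\vb+\vb'\mid U+U'+\sn{\va,\va'})\ge0.
\end{align*}
By induction on length, every excess is nonnegative. Moreover, replacing both tuples by the same linear combinations of their entries cannot increase the excess. To see this, prepend those combinations, which changes none of the spans, and apply (\ref{eqn:fibring}).

\textit{Step 1: we may assume $h(e_1)=1$ and $h(e_1+e_2)=\beta$.} For $\eta>0$, take a pair $(a,U;a',U')$ of length one with $\sigma>0$ and excess at most $\eta\sigma$. Let $(a_i,U_i;a_i',U_i')$, for $i\ge1$, be disjoint copies of it, and put $b_i=a_i+a_i'$ and $Z_i=U_i+U_i'$. By additivity, the pair $((a_1,a_1'),Z_1;(a_2',a_2),Z_2)$ has excess at most $2\eta\sigma$. Hence so does $(b_1,Z_1;b_2,Z_2)$.

Let $\iota$ be the linear map $e_i\mapsto b_i$, and define
\begin{align*}
h'(Y)=h\Big(\iota Y\;\Big|\sum_{i\in\operatorname{supp}Y}Z_i\Big)\Big/\,h(b_1\mid Z_1).
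\end{align*}
By additivity, including further indices $i$ in the conditioning has no effect. It follows that $h'$ is a rank function, and that all its excesses, defined with the same $\beta$, are nonnegative. The denominator is at least $\sigma$ by (\ref{eqn:summax}), so $h'(e_1)=1$ and $h'(e_1+e_2)\le\beta+2\eta$. Replace $h$ by a limit point of these functions as $\eta\to0$.

\textit{Step 2: exact identities.} The pair $((e_1,\dots,e_l),0;(e_{l+1},\dots,e_{2l}),0)$ now has excess zero. Taking linear combinations, so does $((\vu,\va),0;(\vu',\va'),0)$ whenever $(\vu',\va')$ is a disjoint copy of $(\vu,\va)$. All three terms on the right of (\ref{eqn:fibring}) must then vanish, which gives
\begin{align}
h(\va+\va'\mid\sn{\vu+\vu'})=h(\va+\va'\mid\sn{\vu,\vu'})=\beta\,h(\va\mid\sn\vu). \label{eqn:exact}
\end{align}

\textit{Step 3: a contradiction from the characteristic.} Let $k$ be a power of two. Index $2^k$ of the coordinates by $v\in\{0,1\}^k$, and put
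\begin{align*}
s=\sum_ve_v,\qquad a_i=\sum_vv_ie_v,\qquad\va=(a_1,\dots,a_k).
\end{align*}
Repeated use of (\ref{eqn:exact}) gives $h(s)=\beta^k$. Since $a_i$ and $s-a_i$ have disjoint supports, we also have $h(a_i\mid\sn s)=P$, where $P=(2-\beta)\beta^{k-1}$.

Split the cube according to the value of $v_i$. The first equality in (\ref{eqn:exact}) shows that $(a_j)_{j\ne i}$ has the same conditional rank given $\sn s$ as given $\sn{s,a_i}$. Equivalently, $a_i$ still has conditional rank $P$ given $s$ and all the other $a_j$. The chain rule now gives $h(\va\mid\sn s)=kP$.

For each $i$, take a copy $(s_i',a_i')$ of $(s,a_i)$ on a fresh block of coordinates. Let $U'=\sn{s_1',\dots,s_k'}$, so that $h(\va'\mid U')=kP$. By (\ref{eqn:exact}),
\begin{align*}
h(\va+\va'\mid\sn s+U')\le\sum_ih(a_i+a_i'\mid\sn{s,s_i'})=\beta kP.
\end{align*}
Thus $(\va,\sn s;\va',U')$ has excess zero. So does $(a,\sn s;a',U')$, where $a=\sum_ia_i$ and $a'=\sum_ia_i'$. By (\ref{eqn:summax}), this implies
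\begin{align*}
(2-\beta)\,h(a'\mid U')\le\beta\,h(a\mid\sn s).
\end{align*}
On the left, (\ref{eqn:exact}) gives $h(a'\mid U')=\beta^{\log_2k}P$. On the right, the coordinates of $a$ take at most $p$ values, so $a$ is a linear combination of at most $p$ partial sums of $s$. Each has rank at most $h(s)$ by (\ref{eqn:summax}), so $h(a\mid\sn s)\le p\beta^k$. We conclude that $(2-\beta)^2\beta^{\log_2k}\le p\beta^2$, which is false for large $k$.
\end{IEEEproof}

We now apply this to a rank function that measures how much entropy is missing from a random variable.

\begin{lemma}
\label{lem:entropy}
For $\theta\in(0,1)$ there is $C$ such that the following holds. Let $\Delta>0$, let $X$ be a random element of a finite vector space $V_0$ over $\F_p$ with $\HH(X)\ge\dim V_0-\Delta$, and let $Z$ be the difference of two independent copies of $X$. Then some subspace $V\subseteq V_0$ of codimension at most $C\Delta$ satisfies
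\begin{align}
\HH(Z+\xi_V)-\HH(Z)\le\theta\Delta. \label{eqn:smooth}
\end{align}
\end{lemma}

\begin{IEEEproof}
Let $\X=(X_1,X_2,\dots)$ be a finite list of independent copies of $X$, long enough for the supports under discussion. For a subspace $V\subseteq V_0$, define
\begin{align*}
h_V(U)=\HH(\X+\xi_{U\otimes V})-\HH(\X)=\HH(\X\bmod U\otimes V)+\dim U\dim V-\HH(\X).
\end{align*}
The first expression shows that this is nondecreasing in both $U$ and $V$, and that $h_V(e_1)\le\Delta$. The second, together with submodularity of entropy and independence of the $X_i$, shows that $h_V$ is a rank function.

Suppose that $a\notin U$. Choose a linear form $\ell$ with $\ell(U)=0$ and $\ell(a)=1$, and set
\begin{align*}
Y=\sum_i\ell(e_i)X_i,\qquad R=\X\bmod(U+\sn a)\otimes V.
\end{align*}
For $W\subseteq V$, knowing $R$ and $Y\bmod W$ is equivalent to knowing $\X$ modulo $U\otimes V+\sn a\otimes W$. This space equals $U\otimes V$ when $W=0$, and it always contains $(U+\sn a)\otimes W$. Therefore
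\begin{align}
h_V(a\mid U)&=\dim V-\HH(Y\mid R), \label{eqn:dictionary}\\
h_V(U+\sn a)-h_W(U+\sn a)&\ge\dim V-\dim W-\HH(Y\bmod W\mid R). \label{eqn:drop}
\end{align}
Also, $R$ determines the coset of $V$ containing $Y$.

Take $N$ and $c$ from Lemma \ref{lem:rank} with $\gamma=\frac1{8(1+C_p)}$. We use the potential $\sum_{U\subseteq\F_p^N}h_V(U)$, where the sum is over subspaces. It lies between $0$ and $p^{N^2}N\Delta$. We will show that if (\ref{eqn:smooth}) fails for $V$, then some $W\subseteq V$ of codimension at most $3N\Delta$ has potential smaller by at least $c\Delta/2$. Starting from $V_0$, this can happen only a bounded number of times, which proves the lemma.

Suppose then that (\ref{eqn:smooth}) fails. Applying (\ref{eqn:dictionary}) with $U=\sn{e_1+e_2}$ and $a=e_1$ gives
\begin{align*}
2h_V(e_1)-h_V(e_1+e_2)\ge\dim V-\HH(Z\mid Z\bmod V)=\HH(Z+\xi_V)-\HH(Z)>\theta\Delta.
\end{align*}
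Lemma \ref{lem:rank}, applied to $h_V/\Delta$, supplies a pair $(a,U;a',U')$ for which $h_V$ has $\Sigma\le(1+\gamma)\sigma-c\Delta$. By (\ref{eqn:summax}), we have $a\notin U$, $a'\notin U'$ and $\sigma\ge c\Delta$. Also $\sigma\le N\Delta$, and by symmetry we may assume $\sigma\le h_V(a\mid U)\le2\sigma$.

Form $(Y,R)$ and $(Y',R')$ as above, each using only the coordinates in the support of its side of the pair. They are independent. Apply (\ref{eqn:dictionary}) to the subspace $U+U'+\sn{a+a'}$, the vector $a$ and the form $\ell-\ell'$. This gives $2\sigma-\Sigma=\dim V-\HH(Y-Y'\mid R,R')$. Writing $Y_R$ and $Y'_{R'}$ for the conditional distributions, we obtain
\begin{align*}
\E\,d[Y_R;Y'_{R'}]=\Sigma-\sigma\le\gamma\sigma.
\end{align*}
Fix a value $\rho'$ of $R'$ with $\E\,d[Y_R;Y'_{\rho'}]\le\gamma\sigma$. Some value $\rho$ of $R$ has $d[Y_\rho;Y'_{\rho'}]\le\gamma\sigma$. Translating these two distributions into $V$ and applying Theorem \ref{thm:marton}(b), we find $W\subseteq V$ with $d[Y'_{\rho'};\xi_W]\le C_p\gamma\sigma$. The triangle inequality gives $\E\,d[Y_R;\xi_W]\le\sigma/8$. By (\ref{eqn:ruzsa}),
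\begin{align*}
|\HH(Y\mid R)-\dim W|\le\sigma/4,\qquad\HH(Y\bmod W\mid R)\le\sigma/4.
\end{align*}
So (\ref{eqn:dictionary}) places $\dim V-\dim W$ between $3\sigma/4$ and $9\sigma/4$. By (\ref{eqn:drop}), one term of the potential drops by at least $\sigma/2\ge c\Delta/2$, and no term increases.
\end{IEEEproof}

Entropy does not control rare events, so we need a version of Lemma \ref{lem:entropy} for second moments. We obtain it by the sifting and density increment method of Kelley and Meka \cite{KM}.

\begin{lemma}
\label{lem:moment}
For $\theta\in(0,1)$ there is $C_\theta\ge1$ such that the following holds. Let $\Delta\ge C_\theta$, and let $B$ have density at least $p^{-\Delta}$ in a coset of a subspace $V_0$. Then there are a subspace $V\subseteq V_0$ of codimension at most $C_\theta\Delta$ and a nonempty $B'\subseteq B$, contained in a coset of $V$, for which
\begin{align*}
\Phi(z):=|V|\,\Prob_{y,y'\in B'}(y-y'=z)
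\end{align*}
satisfies $\E_{z\in V}\Phi(z)^2\le p^{\theta\Delta}$.
\end{lemma}

\begin{IEEEproof}
Put $L=p^{\theta\Delta/2}$. By taking $C_\theta$ large we may assume $L\ge4^8$. Suppose that $B'\subseteq B$ has density $\alpha\ge p^{-\Delta}$ in a coset of $V$ containing it, and that $\E\,\Phi^2>L^2$. We will increase the density by a factor of $L^{1/8}$, at a cost of $O_\theta(\Delta)$ in codimension. Starting from $V_0$, this can happen at most $16/\theta$ times, which proves the lemma.

Translate $B'$ into $V$. Let $D=(B'-s_1)\cap(B'-s_2)$, where $s_1,s_2$ are independent and uniform in $V$. For $y,y'\in V$ we have $\Prob(y,y'\in D)=\alpha^4\Phi(y-y')^2$. Call $z$ \textit{popular} if $\Phi(z)>\sqrt L$, and let $b(D)$ count the ordered pairs in $D$ whose difference is not popular. Then
\begin{align*}
\E\big[|D|^2-2b(D)\big]\ge\alpha^4|V|^2(L^2-2L)\ge\alpha^4|V|^2.
\end{align*}
So we can fix $D$ of density at least $p^{-2\Delta}$ such that the difference $Z$ of two independent uniform elements of $D$ is popular with probability at least $\frac12$.

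Apply Lemma \ref{lem:entropy} with parameters $2\Delta$ and $\theta/32$. It gives $W\subseteq V$ of codimension $O_\theta(\Delta)$ with $\HH(Z+\xi_W)-\HH(Z)\le\frac18\log L$. The left side is the relative entropy of $Z$ with respect to $Z+\xi_W$. If $Z+\xi_W$ is popular with probability $\pi$, the data processing inequality gives $\frac12\log\frac1\pi-\log2\le\frac18\log L$. Hence $\pi\ge\frac14L^{-1/4}$, and
\begin{align*}
\E\,\Phi(Z+\xi_W)\ge\tfrac14L^{1/4}\ge L^{1/8}.
\end{align*}
Let $\alpha'$ be the largest density of $B'$ in a coset of $W$. The average of $\Phi$ over any coset of $W$ is at most $\alpha'/\alpha$. Thus $\alpha'\ge L^{1/8}\alpha$, as required.
\end{IEEEproof}

The remaining argument passes through a sequence of sets of large Fourier coefficients, as in \cite{BR,BLR}. Each step triples the exponent in the size of the coefficients. Lemma \ref{lem:moment} lets us reduce the exponent in their density by an arbitrarily large constant factor in return.

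\begin{IEEEproof}[Proof of Theorem \ref{thm:spectrum}]
Choose $\theta\in(0,\frac16]$ with $\theta^{-\eps}\ge3$, and then choose $\tau>0$ sufficiently small in terms of $\theta$. We may assume that $3^{1+1/\tau}k\le\tau r$. Otherwise $k/r$ is bounded below, and we can take $V=0$ and let $y$ be the most likely value of $X$.

Put $k_i=3^ik$ and $B_i=\{z:\varphi(z)\ge p^{-k_i}\}$. If $X'$ is an independent copy of $X$, then $\varphi(z)=\E\,\omega^{\Tr(z(X-X'))}$. For independent uniform elements $z,z'$ of any nonempty subset of $B_i$, Cauchy--Schwarz gives
\begin{align*}
\E\,\varphi(z-z')=\E_{X,X'}\big|\E_z\,\omega^{\Tr(z(X-X'))}\big|^2\ge(\E_z\varphi(z))^2\ge p^{-2k_i}.
\end{align*}
Since $\varphi\le1$ and $p^{k_i}\ge2$, it follows that
\begin{align}
\Prob(z-z'\in B_{i+1})\ge p^{-2k_i}-p^{-3k_i}\ge p^{-k_{i+1}}. \label{eqn:differences}
\end{align}

We first find a large subspace in which one of these sets is fairly dense. For some $i\le1/\tau$ we have $|B_{i+1}|\le n^\tau|B_i|$. Since $k_{i+1}\le\tau r$, inequality (\ref{eqn:differences}) and Cauchy--Schwarz show that $z_1-z_2=z_3-z_4$ has at least $n^{-3\tau}|B_i|^3$ solutions in $B_i$. The Balog--Szemer\'edi--Gowers theorem \cite{TV} states that a set $B$ with at least $|B|^3/K$ such solutions, where $K\ge2$, has a subset $B'$ with $|B'|\ge K^{-O(1)}|B|$ and $|B'+B'|\le K^{O(1)}|B'|$. Combining it with Theorem \ref{thm:marton}(a), we find a subspace $V_0$ with a coset containing at least $n^{-C_0\tau}\max(|B_i|,|V_0|)$ elements of $B_i$. Here $C_0$ depends only on $p$. Put $\Delta_0=C_0\tau r$. Then $\dim V_0\ge r/4-\Delta_0$, and $B_i$ has density at least $p^{-\Delta_0}$ in a coset of $V_0$.

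We now improve the density. Let $\Delta_j=(3\theta)^j\Delta_0$ and $C'=\max(C_\theta,3/\theta)$. Suppose that $B_{i+j}$ has density at least $p^{-\Delta_j}$ in a coset of $V_j$, and that $\Delta_j\ge C'k_{i+j}$. Lemma \ref{lem:moment} gives $V_{j+1}\subseteq V_j$ and $B'\subseteq B_{i+j}$. Let $\alpha$ be the density of $B_{i+j+1}$ in $V_{j+1}$. Applying (\ref{eqn:differences}) to $B'$ and using Cauchy--Schwarz, we get
\begin{align*}
p^{-k_{i+j+1}}\le\E_{z\in V_{j+1}}\Phi(z)1_{B_{i+j+1}}(z)\le\big(p^{\theta\Delta_j}\alpha\big)^{1/2}.
\end{align*}
Since $k_{i+j+1}\le\theta\Delta_j$, this gives $\alpha\ge p^{-\Delta_{j+1}}$, and the process continues.

Stop at the first $j$ with $\Delta_j<C'k_{i+j}$. The total loss in dimension from $V_0$ is at most $2C_\theta\Delta_0$, so $\dim V_j\ge r/5$ by our choice of $\tau$. If $j\ge1$, then $(3\theta)^{j-1}r\ge\Delta_{j-1}\ge3^{j-1}k$, and hence $3^{j-1}\le\theta^{-\eps(j-1)}\le(r/k)^\eps$. In all cases,
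\begin{align*}
k_{i+j}\le3^{1+1/\tau}k(r/k)^\eps.
\end{align*}

The average of $\varphi$ over some coset of $V_j$ is at least $p^{-(C'+1)k_{i+j}}$. Let $V$ be the annihilator of $V_j$ under the trace form, so that $\dim V\le4r/5$. By orthogonality of characters, this average is at most $\Prob(X-X'\in V)$, which is at most $\max_y\Prob(X\in y+V)$. This proves the theorem.
\end{IEEEproof}

\end{document}
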